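\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\title[Uniform Sobolev bounds for Hartree equations on $\R$]{Uniform bounds on high Sobolev norms of solutions to Hartree equations on $\R$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper, we study high Sobolev norms of solutions to the Hartree equation on the real line. When the convolution potential is integrable and repulsive, we prove that every solution with data in $H^s$, $s\geq1$, is bounded in $H^s$ for all time. The data need not be small or localized, and the equation is in general not completely integrable. For non-negative potentials with a finite first moment, the same conclusion holds below an explicit mass, and for every solution in $L^6_{t,x}$. For an arbitrary real, even, integrable potential, we replace Sohinger's bound $t^{\frac s3+}$ by $\exp(C\sqrt{\log t})$.
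\end{abstract}

\maketitle

\section{Introduction.}

\subsection{The problem and the main results:}

Let $s\geq 1$. We consider the initial value problem
\begin{equation}\label{eq:H}
\begin{cases}
iu_t+u_{xx}=(V*|u|^2)u,\quad x\in\R,\ t\in\R,\\
u|_{t=0}=\Phi\in H^s(\R).
\end{cases}
\end{equation}
Throughout, $V$ is a real, even, finite measure, with total variation $\|V\|$. The solution is global and bounded in $H^1$, and we ask how large its $H^s$ norm can become. For $V\in L^1$ with $V\geq0$, Sohinger \cite[Theorem 1.2]{So} proved that
\begin{equation}\label{eq:So}
\|u(t)\|_{H^s}\leq C(1+|t|)^{\frac s3+}\|\Phi\|_{H^s}.
\end{equation}

We call $V$ \emph{repulsive} if $V=c\delta_0+U$, where $c\geq0$ and $U\in L^1$ is even and non-increasing on $(0,\infty)$. Examples are $e^{-|x|}$, $e^{-x^2}$, $1_{[-1,1]}$ and $|x|^{-1/2}e^{-|x|}$. Our main result is that there is then no growth at all.

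\begin{theorem}[Uniform bound]\label{T1}
Let $s\geq1$, $\Phi\in H^s$ and $\|\Phi\|_{H^1}\leq A$. If $V$ is repulsive, then
\begin{equation}\label{eq:uniform}
\sup_{t\in\R}\|u(t)\|_{H^s}\leq C(s,V,A)\|\Phi\|_{H^s}.
\end{equation}
More generally, \eqref{eq:uniform} holds if $V=V_0+V_1$, where $V_0$ is repulsive (possibly zero), $V_1\geq0$, and $\|\Phi\|_{L^2}^2\int|x|\,dV_1\leq2$.
\end{theorem}

We deduce it from a criterion in which $V$ may change sign.

\begin{theorem}[An $L^6$ criterion]\label{T2}
Suppose that $\int dV>0$ and $V=V_0+V_1$, where $V_0$ is repulsive and $\int|x|\,d|V_1|<\infty$. Let $s,\Phi,A$ be as above. Then, for every interval $J\ni0$,
$$\sup_{t\in J}\|u(t)\|_{H^s}\leq C(s,V,A)\big(\|\Phi\|_{H^s}+\|u\|_{L^6(J\times\R)}^3\big).$$
\end{theorem}

The last result requires no sign, monotonicity or moment condition. In particular, it covers every potential allowed in \cite{So}.

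\begin{theorem}[Bound for an arbitrary potential]\label{T3}
There is an absolute constant $C_0$ such that, for every real, even, finite measure $V$ and for $s,\Phi,A$ as above,
$$\|u(t)\|_{H^s}\leq C(s,\|V\|,A)\Big(\|\Phi\|_{H^s}+e^{C_0(s-1)\sqrt{\log(2+|t|)}}\,\|\Phi\|_{H^1}\Big).$$
\end{theorem}

\begin{remark}
The bound \eqref{eq:uniform} is optimal in its dependence on time. One would like to have it for all data and all even $V\geq0$ in $L^1$. We neither prove nor disprove this. By Theorem \ref{T2}, when $V$ has a finite first moment, a counterexample would have infinite $L^6_{t,x}$ norm. We do not claim that the rate in Theorem \ref{T3} is sharp.
\end{remark}

\subsection{Motivation and earlier results:}

Growth of high Sobolev norms measures the transfer of mass to high frequencies, which the conservation of mass and energy does not rule out. Polynomial upper bounds go back to Bourgain \cite{B1} and Staffilani \cite{St}; see \cite{BPTV,KRS} for recent results on other equations. For linear equations with smooth time-dependent potentials on tori, Bourgain \cite{B2} obtained the bound $t^{0+}$. We know of no improvement of \eqref{eq:So} in the literature for general $V$.

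Uniform bounds usually come from scattering or from complete integrability. The cubic nonlinearity is long range in one dimension, so the first route is not available for \eqref{eq:H} when $\int dV\neq0$. The second applies when $V=\pm\delta_0$. There Koch and Tataru \cite{KT} and Killip, Vi\c{s}an and Zhang \cite{KVZ} constructed conservation laws at fractional regularities, which supersede \cite[Theorem 1.1]{So}. Theorem \ref{T1} recovers the boundedness for $V=\delta_0$ and $s\geq1$ without using integrability.

The work closest to ours is that of Ifrim and Tataru \cite{IT1}. They prove global $L^6$, bilinear and frequency envelope bounds for defocusing cubic equations with a smooth symbol and data small in $L^2$. Scaling extends their result to large data when $V=\delta_0$. See \cite{IMT} for negative regularity, and \cite{IT2} for long, finite time intervals in the focusing case. In Theorem \ref{T1}, the solution may be large and $\widehat V$ need not be smooth.

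\subsection{Main ideas of the proofs:}

\subsubsection{Theorems \ref{T1} and \ref{T2}:}
We use the interaction Morawetz identity of \cite{CKSTT2}, in the one-dimensional form of \cite{PV,CGT}; see \cite{GV} for Hartree equations. From \cite{IT1} we take the use of frequency localized density-flux identities, the uniformity in a translation parameter, and the division of the quartic error into a flux, a null form and a time derivative. The last of these is a modified energy correction, as in \cite{CKSTT1,So}.

We apply the identity to one dyadic piece $u_N$ and a translate of the \emph{whole} solution. The errors are then quadratic in the high frequencies, and they come with a factor which tends to zero as $N\to\infty$. This factor replaces the smallness of the data. The low frequencies enter only through one a priori Morawetz bound.

\subsubsection{Theorem \ref{T3}:}
Here there may be solitons of many sizes and velocities, so no global Morawetz bound is available. We collapse to a point each frequency interval on which $|\widehat u(t)|^2$ is too concentrated. This is done with the convex minorant construction familiar from sticky particle dynamics \cite{BG}. By conservation of momentum, interactions inside a collapsed interval do not move it. The remaining interactions take place near frequencies where the mass is dilute. We bound them by a functional of Glimm's type \cite{G}, which counts approaching pairs. Its errors are small multiples of the same quantity with a weaker notion of diluteness, and we iterate this about $\sqrt{\log t}$ times.

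\medskip
\textbf{Organization of the paper:} Section 2 fixes the notation. Theorems \ref{T1} and \ref{T2} are proved in Section 3, and Theorem \ref{T3} in Section 4. These two sections are independent. Each uses one auxiliary lemma, proved in Appendix A and Appendix B respectively.

\section{Notation and basic facts.}

The Fourier transform of functions is unitary, while $\widehat V(k)=\int e^{-ikx}dV$. We write
$$D=-i\partial_x,\qquad f^y=f(\cdot+y),\qquad \langle f,g\rangle=\int f\bar g,\qquad W=V*|u|^2.$$
The letters $N,R$ denote powers of $2$. Fix an even smooth $\varphi$ with $0\leq\varphi\leq1$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Let $\varphi_R=\varphi(\cdot/R)$, let $\phi_R$ be the kernel of $\varphi_R(D)$, and let $Q_R=(\varphi_R-\varphi_{R/2})(D)$. An \emph{average} is an integral against a complex measure of total variation $O(1)$.

Convolution with $V$ is bounded on $H^s$ and $L^\infty$, so the standard local theory applies \cite{Ca}. The mass and the energy $\frac12\|u_x\|_2^2+\frac14\int W|u|^2$ are conserved, and $|\int W|u|^2|\lesssim\|V\|\|u\|_2^3\|u_x\|_2$. Hence $u$ is global and $\|u(t)\|_{H^1}\leq C(\|V\|,A)\|\Phi\|_{H^1}$. The solutions with data $\varphi_N(D)\Phi$ converge to $u$ in $C(J;H^s)$ for compact $J$, and so also in $L^6(J\times\R)$. We may therefore assume that $\Phi\in H^\infty$ and that all time intervals are compact.

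Let $\rho_v=|v|^2$, $p_v=\im(\bar vv_x)$ and $e_v=2|v_x|^2-\frac12\partial_x^2\rho_v$. We omit the index when $v=u$. If $iv_t+v_{xx}=F$, then
\begin{equation}\label{eq:local}
\begin{split}
\partial_t\rho_v+2\partial_xp_v&=S^0:=2\im(\bar vF),\\
\partial_tp_v+\partial_xe_v&=S^1:=\re(\bar Fv_x-\bar vF_x).
\end{split}
\end{equation}
Direct computation gives
\begin{align}
\int(e_v\rho_z+\rho_ve_z-4p_vp_z)&=2\|\partial_x(v\bar z)\|_2^2,\label{eq:id1}\\
\int(p_v\rho_z-\rho_vp_z)&=\langle D(v\bar z),v\bar z\rangle.\label{eq:id2}
\end{align}

We decompose the nonlinearity according to the spread of its frequencies. Let $\C_{\leq R}(f_1,f_2,f_3)$ be the function whose Fourier transform at $\xi_4$ is
$$\frac1{2\pi}\int_{\xi_1-\xi_2+\xi_3=\xi_4}(\widehat V\varphi_R)(\xi_1-\xi_2)\,\varphi_R(\xi_3-\xi_2)\,\widehat f_1(\xi_1)\overline{\widehat f_2(\xi_2)}\widehat f_3(\xi_3),$$
and let $\C_R=\C_{\leq R}-\C_{\leq R/2}$. In both expressions, $\xi_1,\dots,\xi_4$ lie in an interval of length $4R$. In physical space,
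\begin{align}
\C_{\leq R}&=\int f_3^y\;V*\phi_R*(f_1\overline{f_2^y})\;\phi_R(y)\,dy,\label{eq:Clow}\\
\C_R&=\int f_3^y\;V*Q_R(f_1\overline{f_2^y})\;\phi_R(y)\,dy+\int f_1^y\;Q_R(f_3\overline{f_2^y})\;(V*\phi_{R/2})(y)\,dy.\label{eq:CR}
\end{align}
The symbol $m$ of either operator is real, and is even in each of $\xi_1-\xi_2$ and $\xi_3-\xi_2$. Permuting the indices to $(3,4,1,2)$ and to $(2,1,4,3)$, we obtain, for real $\Theta$,
\begin{multline}\label{eq:sym}
\im\langle\C(f,f,f),\Theta(D)f\rangle\\
=-\frac1{8\pi}\im\int\big(\Theta(\xi_1)-\Theta(\xi_2)+\Theta(\xi_3)-\Theta(\xi_4)\big)\,m\,\widehat f(\xi_1)\overline{\widehat f(\xi_2)}\widehat f(\xi_3)\overline{\widehat f(\xi_4)}.
\end{multline}
The bracket vanishes if $\Theta$ is affine on an interval containing the four frequencies.

\section{The uniform bound.}

In this section, $V$ is as in Theorem \ref{T2}, and constants depend on $s,V,A$. Space-time integrals and norms are taken over $J\times\R$.

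\subsection{The pressure and the interaction Morawetz identity:}

We write
$$G:=-xV'=G_0+G_1',\qquad G_0=-xV_0'+V_1,\qquad G_1=-xV_1.$$
Since $V_0$ is a positive combination of $\delta_0$ and of functions $1_{[-r,r]}$, the distribution $-xV_0'$ is a non-negative finite measure. So $G_0$ and $G_1$ are finite measures. Moreover, $\widehat G=(k\widehat V)'$ and $\int dG_0=\widehat V(0)>0$.

For a symbol $q$ on $\R^4$, define
$$\Lambda[q](x)=\frac1{(2\pi)^2}\int q\,e^{ix\kappa}\,\widehat u(\xi_1)\overline{\widehat u(\xi_2)}\widehat u(\xi_3)\overline{\widehat u(\xi_4)}\,d\xi,$$
where we use the notation
$$k=\xi_1-\xi_2,\quad k'=\xi_3-\xi_4,\quad\kappa=k+k',\quad \xi_{ij}=\tfrac{\xi_i+\xi_j}2,\quad l=\xi_{12}-\xi_{34},\quad\bar\xi=\tfrac14\sum\xi_i.$$
Suppose that $q$ is invariant under exchanging $(\xi_1,\xi_2)$ with $(\xi_3,\xi_4)$. Since $k\widehat V(k)+k'\widehat V(k')=\int_{-k'}^k\widehat G$, symmetrization gives
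\begin{equation}\label{eq:flux}
\Lambda[ik\widehat V(k)q]=\partial_x\Pi[q],\qquad \Pi[q]:=\frac12\Lambda\Big[q\int_0^1\widehat G\big(\theta k-(1-\theta)k'\big)d\theta\Big].
\end{equation}
If $q=\prod b(\xi_i)$ with $b$ real, and $\varrho=|b(D)u|^2$, then $\Pi[q]$ equals
\begin{equation}\label{eq:pressure}
\Pi(\varrho):=\frac12\int_0^1\Big(\int\varrho^{\theta r}\varrho^{(\theta-1)r}dG_0(r)-\int\partial_r\big(\varrho^{\theta r}\varrho^{(\theta-1)r}\big)dG_1(r)\Big)d\theta.
\end{equation}
In particular $\rho W_x=\partial_x\Pi(\rho)$, which is a form of the Irving--Kirkwood stress formula \cite{IK}.

Fix $y\in\R$, and let $M=\int_{-\infty}^x\rho^y$ and $P=\int_{-\infty}^xp^y$. These functions are bounded, and $M_t=-2p^y$, $P_t=-e^y-\Pi(\rho^y)$. By \eqref{eq:local} and \eqref{eq:id1},
\begin{equation}\label{eq:Mor}
\frac d{dt}\int(p_vM-\rho_vP)=2\|\partial_x(v\overline{u^y})\|_2^2+\int\rho_v\Pi(\rho^y)+\int(MS^1-PS^0).
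\end{equation}
For $v=u$, the last integral is $\int\rho^y\Pi(\rho)$. We will use the translation invariant seminorm
$$\|f\|_*^2:=\sup_{y\in\R}\iint\Big(|\partial_x(f\overline{u^y})|^2+|f|^2|u^y|^4\Big).$$

\begin{lemma}\label{L:apriori}
One has $\|u\|_*\lesssim\|\Phi\|_{H^1}+\|u\|_{L^6_{t,x}}^3$. Under the assumptions of Theorem \ref{T1}, one also has $\|u\|_{L^6_{t,x}}^3\lesssim\|\Phi\|_{H^1}$.
\end{lemma}

\begin{proof}
We integrate \eqref{eq:Mor} with $v=u$. By \eqref{eq:pressure} and H\"older's inequality,
$$\|u\|_*^2\lesssim\|\Phi\|_{H^1}^2+\|u\|_{L^6_{t,x}}^6+\|\rho\|_{L^4_{t,x}}^2\|\rho_x\|_{L^2_{t,x}}.$$
The last term is $\lesssim\|u\|_{L^6_{t,x}}^3\|u\|_*$, which gives the first claim.

For the second claim, $G_0\geq0$. Let $\mathcal M=\|\Phi\|_2^2$, so that $\mathcal M\|G_1\|\leq2$. From $\|\rho\|_\infty^{3/2}\leq\frac34\mathcal M^{1/2}\|\rho_x\|_2$ we get
$$\Big|\partial_r\int\rho\,\rho^{\theta r}\rho^{(\theta-1)r}dx\Big|\leq\|\rho\|_4^2\|\rho_x\|_2\leq\tfrac34\mathcal M\|\rho_x\|_2^2.$$
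Choose $r_*$ with $G_0([-r_*,r_*])>0$. Choose a positive measure $\leq G_0$, supported in this interval, whose mass $\tau>0$ satisfies $\tau r_*A^2\leq\frac13$. Discarding the rest of $G_0$, we find
$$2\int\rho\,\Pi(\rho)\geq\tau\int\rho^3-\tfrac34\mathcal M\big(\tau r_*+\|G_1\|\big)\|\rho_x\|_2^2\geq\tau\int\rho^3-\tfrac74\|\rho_x\|_2^2.$$
We now integrate \eqref{eq:Mor} with $v=u$ and $y=0$.
\end{proof}

\subsection{A high frequency bound and proof of Theorems \ref{T1} and \ref{T2}:}

Choose a real, even, smooth $b_1$, supported in $\frac12\leq|\xi|\leq2$, such that $b_N=b_1(\cdot/N)$ satisfies $\sum_Nb_N^2=1$ for $\xi\neq0$. Let $u_N=b_N^2(D)u$, and put
$$\E_N=\Big(\sum_{K\geq2^{-11}N}\|u_K\|_{L^\infty_tL^2_x}\Big)^2,\qquad\Y_N=\Big(\sum_{K\geq2^{-11}N}\|u_K\|_*\Big)^2,$$
where $K$ is dyadic. Let $\varepsilon_N=N^{-1/4}+|G_0|(\{|r|>N^{1/4}\})$. Then $\varepsilon_N$ decreases to $0$.

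\begin{proposition}\label{P:high}
For $N\geq2^{11}$,
\begin{align}
\|u_N\|_{L^\infty_tL^2_x}^2&\leq\|u_N(0)\|_2^2+CN^{-2}(\E_N+\Y_N),\label{eq:energy}\\
\|u_N\|_*^2&\lesssim N\E_N+\varepsilon_N\Y_N.\label{eq:highMor}
\end{align}
\end{proposition}

\begin{proof}[Proof of Theorems \ref{T1} and \ref{T2}, assuming Proposition \ref{P:high}]
Let
$$\mathcal S=\sum_{N\geq1}N^{2s}\|u_N\|_{L^\infty_tL^2_x}^2,\qquad\mathcal R=\sum_{N\geq1}N^{2s-1}\|u_N\|_*^2.$$
Both are finite, as $u$ is smooth and $J$ is compact. Since $2s-1>0$, Schur's test gives $\sum N^{2s}\E_N\lesssim\mathcal S$ and $\sum N^{2s-1}\Y_N\lesssim\mathcal R$, the sums being over $N\geq2^{11}$. We apply the proposition for $N\geq N_0$. For $N<N_0$ we use $\|u_N\|_2\lesssim\|\Phi\|_2$ and $\|u_N\|_*\lesssim\|u\|_*$. This yields
$$\mathcal S\lesssim N_0^{2s}\|\Phi\|_{H^s}^2+N_0^{-1}(\mathcal S+\mathcal R),\qquad\mathcal R\lesssim\mathcal S+\varepsilon_{N_0}\mathcal R+N_0^{2s}\|u\|_*^2.$$
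For $N_0=N_0(s,V,A)$ large, it follows that $\mathcal S\lesssim\|\Phi\|_{H^s}^2+\|u\|_*^2$. Both theorems now follow from Lemma \ref{L:apriori}. (The cases $V=0$ and $\Phi=0$ of Theorem \ref{T1} are trivial.)
\end{proof}

\subsection{Proof of Proposition \ref{P:high}:}

We fix $N$ and write $b=b_N$, $a=b^2$, $v=u_N$, $\E=\E_N$, $\Y=\Y_N$. The sources $S^0,S^1$ are those of \eqref{eq:local}, with $F=a(D)(Wu)$. Let $u_{lo}=\varphi(2^{10}D/N)u$ and $u_{hi}=u-u_{lo}$.

A \emph{factor} is an average of translates of $u$, and a \emph{high factor} is an average of translates of $u_{hi}$. If $f$ is a high factor and $g,g'$ are factors, then
\begin{equation}\label{eq:factors}
\begin{gathered}
\|\partial_x(f\bar g)\|_{L^2_{t,x}}+\|fgg'\|_{L^2_{t,x}}\lesssim\Y^{1/2},\\
\|f\|_{L^\infty_tL^2_x}\lesssim\E^{1/2},\qquad\|f\|_{L^\infty_{t,x}}\lesssim N^{-1/2},\qquad\|g\|_{L^\infty_{t,x}}\lesssim1.
\end{gathered}
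\end{equation}
These follow from the inequalities of Minkowski and Cauchy--Schwarz, and from the $H^1$ bound. In particular, a product of six factors, two of which are high, has $L^1_{t,x}$ norm $O(\Y)$.

We call a symbol $\Gamma$ \emph{admissible} if it is supported where $N/8\leq|\xi_i|\leq8N$ for all $i$, and its inverse Fourier transform has $L^1(\R^4)$ norm $O(1)$. This class is preserved under multiplication by $\widehat V(k)$ and by $\xi_i/N$. For such $\Gamma$, the function $\Lambda[\Gamma]$ is an average of products $f_1\bar f_2f_3\bar f_4$. Here the $f_i$ are translates of the high factor $\tilde a(D)u$, where $\tilde a$ is a bump at scale $N$, equal to $1$ on $N/8\leq|\xi|\leq8N$ and supported in $N/16\leq|\xi|\leq16N$.

We will need the following cancellation. For admissible $\Gamma$ and $\xi_*\in\{\xi_{12},\xi_{34},\bar\xi\}$,
\begin{equation}\label{eq:null}
\Big|\iint\big(\rho^y\Lambda[\xi_*\Gamma]-p^y\Lambda[\Gamma]\big)\Big|\lesssim N^{-1/2}\Y.
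\end{equation}
To see this, let $\eta_1,\eta_2$ be the frequencies in $u^y$ and $\overline{u^y}$, labeled as for $\xi_1,\xi_2$, and let $\eta=\frac12(\eta_1+\eta_2)$. The integrand has symbol $(\xi_*-\eta)\Gamma$. Now $2(\xi_{34}-\eta)=(\xi_3-\eta_2)+(\xi_4-\eta_1)$, and similarly for $\xi_{12}$ and $\bar\xi$. Each difference is a derivative falling on a product $f_i\overline{u^y}$ or on its conjugate. By \eqref{eq:factors}, this derivative is $O(\Y^{1/2})$ in $L^2_{t,x}$, and the product of the other four factors is $O(N^{-1/2}\Y^{1/2})$.

Let $\chi$ be a smooth bump, equal to $1$ on $\frac12\leq|\xi|\leq2$ and supported in $\frac14\leq|\xi|\leq4$. Define
$$\omega_0=(a^2)'(\bar\xi)\prod_i\chi(\xi_i/N),\qquad\omega_1=\bar\xi\,\omega_0+\prod_ib(\xi_i).$$
The next lemma says that the sources are fluxes, up to small errors. It is proved in Appendix A.

\begin{lemma}\label{L:sources}
Let $w$ be one of $1$, $M$, $P/N$, and let $j\in\{0,1\}$. On every subinterval of $J$, and uniformly in $y$,
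$$\iint wS^j=\iint w_x\Pi[\omega_j]+O\big(N^{j-2}(\E+\Y)\big).$$
\end{lemma}

Taking $w=1$ and $j=0$ gives \eqref{eq:energy}. For \eqref{eq:highMor}, we integrate \eqref{eq:Mor} over $J$. The boundary terms are $O(N\E)$. Let $\varrho=|b(D)u|^2$. By Lemma \ref{L:sources},
$$\iint(MS^1-PS^0)=\iint\rho^y\Pi(\varrho)+\iint\big(\rho^y\Pi[\bar\xi\omega_0]-p^y\Pi[\omega_0]\big)+O\big(N^{-1}(\E+\Y)\big).$$
The symbol of $\Pi[\omega_0]$ is admissible, because $N\omega_0$ is admissible and $\widehat G(\zeta)=\widehat G_0(\zeta)+i\zeta\widehat G_1(\zeta)$. So the second integral on the right is $O(N^{-1/2}\Y)$ by \eqref{eq:null}. It remains to show that
\begin{equation}\label{eq:coercive}
\iint\big(\rho_v\Pi(\rho^y)+\rho^y\Pi(\varrho)\big)=\frac{\widehat V(0)}2\iint\big(\rho_v(\rho^y)^2+\rho^y\varrho^2\big)+O(\varepsilon_N\Y).
\end{equation}

We claim that, for all $z,z'\in\R$,
\begin{equation}\label{eq:shift}
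\iint\rho_v\,\rho^z\,|\partial_x\rho^{z'}|+\iint\rho^y\varrho^z\,|\partial_x\varrho^{z'}|\lesssim N^{-1/2}\Y.
\end{equation}
For the second integral, this is immediate from \eqref{eq:factors}. The same is true of the first, except for the part in which $\rho^{z'}$ is replaced by $|u_{lo}^{z'}|^2$. Let $g$ be $u_{lo}^{z'}$ or $N^{-1}\partial_xu_{lo}^{z'}$. Then $g$ is a factor, and $v\bar g$ has frequencies $\geq N/4$ in absolute value. Thus $\|vg\|_{L^2_{t,x}}\lesssim N^{-1}\Y^{1/2}$, and the remaining part is $O(N^{-1}\Y)$. This proves \eqref{eq:shift}.

We now insert \eqref{eq:pressure} on the left of \eqref{eq:coercive}. By \eqref{eq:shift}, the $G_1$ terms are $O(N^{-1/2}\Y)$. In the $G_0$ terms, replacing $r$ by $0$ costs $O(|r|N^{-1/2}\Y)$ by \eqref{eq:shift}, and also $O(\Y)$ by \eqref{eq:factors}. We use the first bound for $|r|\leq N^{1/4}$ and the second otherwise. This proves \eqref{eq:coercive}. Since $\widehat V(0)>0$, taking the supremum in $y$ gives \eqref{eq:highMor}. \qed

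\section{The bound for an arbitrary potential.}

We may assume that $s>1$ and, by time reversal, work on $[0,T]$ with $T\geq2$. Dividing $u$ by $\sup_t\|u(t)\|_{H^1}$ and changing $V$ accordingly, we may also assume that $\|u(t)\|_{H^1}\leq1$. Implicit constants depend on $s$ and on a bound for $\|V\|$. Let
$$\mu_t=|\widehat u(t,\xi)|^2d\xi,\qquad m(K)=\sup_{0\leq t\leq T}\mu_t(\{|\xi|\geq K\}).$$

\subsection{An iteration bound and proof of Theorem \ref{T3}:}

Fix $N\geq N_0:=C_*e^{C_0\sqrt{\log T}}$, where $C_0\geq1$ is absolute and $C_*=C_*(s,\|V\|)$ is large. Let $Z\sim TN^{2s+2}$ be a power of $2$, and put $h=1/Z$ and $L=\log Z$. We write $f\lessapprox g$ for $f\leq CL^Cg$. Since $L\lesssim(\log N)^2$, each such factor $CL^C$ is at most $N^{1/8}$ once $C_*$ is large.

Below, $I$ denotes a half-open dyadic interval of length $R\in(h,Z]$ and center $\lambda_I$. Let $u_I=\varphi_{16R}(D-\lambda_I)u$, and define
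$$\beta_I(t,y)=\big\|1_{\{R/4\leq|D|\leq4R\}}(u_I\overline{u_I^y})\big\|_{L^2_x}^2.$$
We say that $I$ is \emph{$\epsilon$-good} at time $t$ if
$$\mu_t([\lambda_I-d,\lambda_I+d])\leq\epsilon d\quad\text{for all }d\geq R.$$
The quantity to be iterated is
$$X(\epsilon,K)=\sup_y\sum_{I\not\subset(-K,K)}|I|\int_0^T1_{\{I\text{ is $\epsilon$-good at time }t\}}\,\beta_I(t,y)\,dt.$$
We have $\beta_I\lesssim\min(\|u_I\|_2^2,R^{-2}\|u_I\|_{H^1}^2)$. Hence
\begin{equation}\label{eq:trivial}
\sum_{|I|=R}R\beta_I\lesssim\min(R,R^{-1}),\qquad X(\epsilon,K)\lesssim T.
\end{equation}

\begin{proposition}\label{P:iter}
There is an absolute constant $C_1$, a power of $2$, such that for $0\leq t\leq T$,
\begin{equation}\label{eq:tail}
\mu_t([4N,\infty))\leq\mu_0([N,\infty))+N^{-7/8}\big(X(C_1N^{-1/2},N/C_1)+Th\big).
\end{equation}
Moreover, if $N^{-1/2}\leq\epsilon\leq N^{-1/4}$ and $K\geq N^{3/4}$, then
\begin{equation}\label{eq:iter}
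X(\epsilon,K)\lessapprox m(K/C_1)+\epsilon X(C_1\epsilon,K/C_1)+Th.
\end{equation}
\end{proposition}

\begin{proof}[Proof of Theorem \ref{T3}, assuming Proposition \ref{P:iter}]
Let $X_i=X(C_1^iN^{-1/2},C_1^{-i}N)$ and $n=\lfloor\log N/(4\log C_1)\rfloor$. For $1\leq i\leq n$, \eqref{eq:iter} gives
$$X_i\leq N^{1/8}\big(m(C_1^{-i-1}N)+Th\big)+N^{-1/8}X_{i+1}.$$
By \eqref{eq:trivial}, $X_{n+1}\lesssim T$. If $C_0$ and $C_*$ are large, then $N^{-n/8}T\leq N^{-2s-1}$; the choice of $C_0$ depends only on $C_1$. We insert the resulting bound for $X_1$ in \eqref{eq:tail}, and argue in the same way for the solution $u(t,-x)$. For every $N\geq N_0$, we obtain
$$m(4N)\lesssim\mu_0(\{|\xi|\geq N\})+N^{-3/4}\sum_{0\leq i<n}N^{-i/8}m(C_1^{-i-2}N)+N^{-2s-1}.$$
The dyadic sum $\mathcal S=\sum_{K\geq1}K^{2s}m(K)$ is finite, since $u$ is smooth. We multiply by $N^{2s}$ and sum over $N\geq N_0$, and we use $m(K)\leq K^{-2}$ for $K<4N_0$. This gives
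$$\mathcal S\lesssim\|\Phi\|_{H^s}^2+N_0^{2s-2}+N_0^{-3/4}\sum_{i\geq0}\big(C_1^{2s}N_0^{-1/8}\big)^i\,\mathcal S.$$
For large $C_*$ the last term is absorbed. Undoing the normalization proves the theorem.
\end{proof}

\subsection{The collapsed frequency variable:}

Let $H$ be smooth and non-decreasing, with $H=0$ on $(-\infty,-1]$, $H=1$ on $[1,\infty)$, and $\sum_{i\in\mathbb Z}H'(\cdot-i)=1$. Given $N^{-1/2}\leq\delta<1$, define, for $n\in\mathbb Z$,
$$H_n(\xi)=H(\xi/h-n),\qquad f_n(t)=\int H_n\,d\mu_t,\qquad z_n=nh+f_n/\delta.$$
Let $\Sigma_0=0$ and $\Sigma_{n+1}-\Sigma_n=z_n$. Let $\Sigma^*$ be the greatest convex minorant of $\Sigma$ on $\mathbb Z$, and set
$$c_n(t)=\Sigma^*_{n+1}-\Sigma^*_n.$$
We call $n$ a \emph{contact} if $\Sigma_n=\Sigma_n^*$. If $a<b$ are consecutive contacts, we call $B=[a,b)\cap\mathbb Z$ a \emph{block}, and write $|B|=(b-a)h$. On $B$, $c_n$ is equal to the mean $c_B$ of the $z_i$, $i\in B$. The following lemma is proved in Appendix B.

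\begin{lemma}\label{L:blocks}
The blocks partition $\mathbb Z$, and the following hold.
\begin{enumerate}
\item[(a)] $0\leq c_n-c_{n-1}\leq h$. If $n$ is in the block $[a,b)$, then $(b-1-a)h\leq1/\delta$ and $f_{b-1}\leq\delta(c_n-nh)\leq f_a$. In particular, $|c_n-nh|\leq1/\delta$.
\item[(b)] If $n$ is a contact, then $\mu_t([nh-d,nh+d])\leq12\delta d$ for $d\geq h$. Hence every $I\ni nh$ is $18\delta$-good.
\item[(c)] If $I$ is $2^{-16}\delta$-good, there is $\gamma\in\R$ such that, for all $n$,
$$|c_n-nh-\gamma|\leq2^{-16}(|nh-\lambda_I|+|I|).$$
\item[(d)] Each $c_n$ is Lipschitz in $t$. For almost every $t$, the derivative $\dot c_n$ has a constant value $\dot c_B$ on each block, and $\delta|B|\dot c_B=h\sum_{n\in B}\dot f_n$.
\end{enumerate}
\end{lemma}

We next record the multilinear estimates. A symbol $q$ is \emph{tame} if $\|q'\|_1\lesssim1$ and $\|q\|_1+\|q''\|_1\lesssim Z$. The kernel of $q(D)$ is then bounded by a multiple of
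$$\psi(y)=\min(Z,|y|^{-1},Zy^{-2}),$$
and $\|\psi\|_1\lesssim L$. Let $\sigma$ be the tenfold convolution power of $\delta_0+|V|+\psi\,dy$, and let
$$\bar\beta_I(t)=\int\beta_I(t,y)\,d\sigma(y).$$
The measure $\sigma$ has mass $\lessapprox1$, and it does not depend on $t$ or $I$.

Let $\K=q_0(D)\C_R(q_1(D)u_I,q_2(D)u_I,q_3(D)u_I)$, where $R=|I|$, and let each of $q_0,\dots,q_4$ be tame or equal to $1$. If $\widehat w$ is supported in $[-R/4,R/4]$, then
\begin{equation}\label{eq:four}
\|\K\|_2\lessapprox\|u_I\|_\infty\bar\beta_I^{1/2},\qquad|\langle\K,w\,q_4(D)u_I\rangle|\lessapprox\|w\|_\infty\bar\beta_I.
\end{equation}
Indeed, by \eqref{eq:CR}, $\K$ is a superposition of terms $u_I^{y_1}Q_R(u_I^{y_2}\overline{u_I^{y_3}})$, and $q_4(D)u_I$ is a superposition of translates $u_I^{y_4}$. In the pairing, only the frequencies of $u_I^{y_1}\overline{u_I^{y_4}}$ of size between $R/4$ and $4R$ contribute. The differences $y_3-y_2$ and $y_4-y_1$ are distributed according to measures $\lessapprox\sigma$. So \eqref{eq:four} follows from the Cauchy--Schwarz inequality.

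The other scales are collected in $\C_{err}=\C_{\leq h}+\sum_{R>Z}\C_R$. By \eqref{eq:Clow} and \eqref{eq:CR},
\begin{equation}\label{eq:err}
\|\C_{err}(u,u,f)\|_2\lesssim h\|f\|_{H^1}.
\end{equation}

Given $K_1\geq4/\delta$, let $\X(t)=\sum|I|\bar\beta_I(t)$, the sum being over those $I\not\subset(-K_1/2,K_1/2)$ which are $18\delta$-good at time $t$. Thus
\begin{equation}\label{eq:intX}
\int_0^T\X\,dt\lessapprox X(18\delta,K_1/2).
\end{equation}

\begin{lemma}\label{L:motion}
For almost every $t$, one has $\delta\sum_{|c_B|\geq K_1}|B|\,|\dot c_B|\lessapprox\X(t)+h$.
\end{lemma}

\begin{proof}
Let $\N_R(\Theta)=2\im\langle\C_R(u,u,u),\Theta(D)u\rangle$, and define $\N_{err}$ likewise. Then
$$\dot f_n=\sum_{h<R\leq Z}\N_R(H_n)+\N_{err}(H_n).$$
By \eqref{eq:sym}, $\N_{err}(1)=0$. Also $h\sum_{n\geq0}H_n+h\sum_{n<0}(1-H_n)\lesssim1+|\xi|$. So \eqref{eq:err} gives $h\sum_n|\N_{err}(H_n)|\lesssim h$.

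Let $\Theta_n=h\sum_{i\geq n}H_i$. Both $H_n$ and $\Theta_n$ are affine on each side of $[(n-1)h,(n+1)h]$. Suppose that $|I|=R$ and that $nh$ is within $R$ of $I$. In \eqref{eq:sym}, only frequencies within $7R$ of $\lambda_I$ contribute. We may thus replace $u$ by $u_I$, and afterwards multiply $H_n$ and $\Theta_n/R$ by $\varphi_{64R}(\cdot-\lambda_I)$, which makes them tame. By \eqref{eq:four},
$$|\N_R(H_n)|+R^{-1}|\N_R(\Theta_n)|\lessapprox\bar\beta_I.$$

Let $B=[a,b)$, and let $I_a\ni ah$ and $I_b\ni bh$ have length $R$. Since $h\sum_{n\in B}H_n=\Theta_a-\Theta_b$,
$$\Big|h\sum_{n\in B}\N_R(H_n)\Big|\lessapprox\begin{cases}|B|\,\bar\beta_{I_a},&|B|\leq R,\\ R(\bar\beta_{I_a}+\bar\beta_{I_b}),&|B|>R.\end{cases}$$
If $|c_B|\geq K_1$, then $I_a$ and $I_b$ occur in $\X(t)$, by Lemma \ref{L:blocks}(a),(b). The blocks of the first kind which start in a given $I$ have total length at most $2R$. Only $O(1)$ blocks of the second kind have an endpoint in $I$. We sum over $B$ and $R$, and use Lemma \ref{L:blocks}(d).
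\end{proof}

\subsection{Proof of Proposition \ref{P:iter}:}

To prove \eqref{eq:tail}, take $\delta=N^{-1/2}$ and $K_1=N$. For $2N\leq nh<3N$, Lemma \ref{L:blocks}(a) gives
$$\mu_t([4N,\infty))\leq\delta(c_n(t)-nh)\leq\mu_t([N,\infty)).$$
We average over these $N/h$ indices. The change of the average between the times $0$ and $t$ is at most $N^{-1}\delta\int_0^T\sum_{|c_B|\geq N}|B||\dot c_B|\,dt$. So \eqref{eq:tail} follows from Lemma \ref{L:motion} and \eqref{eq:intX}.

We turn to \eqref{eq:iter}, and take $\delta=2^{16}\epsilon$. There are $O(L)$ scales, so it suffices to treat one length $R$. By \eqref{eq:trivial}, we may assume that $R\geq2^{11}h$. Put $r=R/16$ and $J_0=1100$.

Let $\chi$ and $\tilde\chi$ be smooth functions with values in $[0,1]$. We require $\chi=1$ for $|x|\leq0.6$ and $\chi=0$ for $|x|\geq0.7$, while $\tilde\chi=1$ for $|x|\leq J_0+1.6$ and $\tilde\chi=0$ for $|x|\geq J_0+1.7$. For $j\in\mathbb Z$, define
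\begin{gather*}
A_j(t,\xi)=\sum_n\chi(c_n/r-j)(H_n-H_{n+1})(\xi),\qquad v_j=A_j(t,D)u,\\
\ell_j=h\sum_n\tilde\chi(c_n/r-j),\qquad\zeta_j=\varphi\big(2^{-12}\ell_j/r\big).
\end{gather*}
Thus $v_j$ is a window in the collapsed variable, and $\zeta_j$ switches it off when it becomes too wide in $\xi$. Let $\mathcal P$ be the set of pairs $(j,j')$ with $2\leq j-j'\leq J_0$ and $(|j|+600)r\geq K/2$. Set
$$Y=\sup_y\sum_{\mathcal P}r\int_0^T\zeta_j\|v_j\overline{v_{j'}^y}\|_2^2\,dt.$$
This is finite, since $\sum_jA_j\leq2$.

\medskip
\textbf{Step 1: Reduction to $Y$.}
Suppose that $I\not\subset(-K,K)$ has length $R$ and is $\epsilon$-good at time $t$. Split $u_I$ into $O(1)$ pieces $q(D)u$, with $q$ tame and supported in an interval of length $r/10$. Consider the indices $n$ for which $H_n-H_{n+1}$ meets the support of $q$. By Lemma \ref{L:blocks}(a), their $c_n$ lie in an interval of length $r/5$. Hence $A_j=1$ on the support of $q$ for some $j$, and $q(D)u=q(D)v_j$.

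Two pieces contribute to $\beta_I$ only if their supports are at least $3.8r$ apart. Lemma \ref{L:blocks}(c) gives $|c_n-nh-\gamma|\leq r/100$ for the indices in question. So the corresponding $j>j'$ satisfy $2\leq j-j'\leq J_0$. The same statement gives $\ell_j\leq2^{12}r$, that is, $\zeta_j=1$. Finally, $|c_n-nh|\leq1/\delta\leq K/2$ shows that $(j,j')\in\mathcal P$.

Since $A_j$ is then supported in an interval of length $O(r)$, each pair arises from $O(1)$ intervals $I$. Writing $q(D)$ in terms of its kernel, which is $O(\psi)$, we conclude that the scale $R$ contributes $\lessapprox Y$ to $X(\epsilon,K)$.

\medskip
\textbf{Step 2: The interaction functional.}
Fix $y$. For $(j,j')\in\mathcal P$, let
$$\mathcal J=\iint_{x>x'}|v_j(x)|^2|v_{j'}^y(x')|^2\,dx\,dx'.$$
By Lemma \ref{L:blocks}(a), $v_j\overline{v_{j'}^y}$ has frequencies $\geq r/2$. Therefore \eqref{eq:local} and \eqref{eq:id2} give
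\begin{equation}\label{eq:Glimm}
\dot{\mathcal J}\geq r\|v_j\overline{v_{j'}^y}\|_2^2-2|\langle[A_j,W]u,wv_j\rangle|-2|\langle\dot A_ju,wv_j\rangle|-\cdots,
\end{equation}
where $w=\int_{-\infty}^x|v_{j'}^y|^2$. The dots stand for two terms in which $v_j$ and $v_{j'}^y$ exchange roles. They are estimated in the same way. We will integrate $\frac d{dt}(\zeta_j\mathcal J)$ and sum over $\mathcal P$.

Only times with $\ell_j\leq2^{13}r$ matter. At such times, the $n$ with $|c_n/r-j|\leq J_0+1$ form an interval which begins at a contact and has $O(r/h)$ elements. By Lemma \ref{L:blocks}(b) and Bernstein's inequality, for $i\in\{j,j'\}$,
\begin{equation}\label{eq:small}
\|v_i\|_2^2\lesssim\delta r,\qquad\|v_i\|_\infty\lesssim\delta^{1/2}r,\qquad\|w\|_\infty=\|w_x\|_1\lesssim\delta r.
\end{equation}
Also, $A_i$ is tame.

If $|c|\geq0.3r$ and $|c/r-j|\leq J_0+2$, then the definition of $\mathcal P$ gives $|c|\geq K_1:=c_*K$, with $c_*>0$ absolute. This applies wherever one of $\chi(c/r-j)$, $\chi(c/r-j')$, $\tilde\chi(c/r-j)$ has a non-zero derivative. It also applies on the support of $\chi(c/r-i)$ for $i\in\{j,j'\}\setminus\{0\}$. We use this $K_1$ in the definition of $\X$; note that $K_1\geq4/\delta$. Since one of $j,j'$ is non-zero,
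\begin{equation}\label{eq:boundary}
\sum_{\mathcal P}\mathcal J\lesssim m(K_1/2).
\end{equation}

\medskip
\textbf{Step 3: The commutator.}
By \eqref{eq:err}, the part of $[A_j,W]u$ which comes from $\C_{err}$ contributes $O(h)$ after summation over $\mathcal P$. For the rest, write $A_j=\sum_n\alpha_nH_n$, where $\alpha_n=\chi(c_n/r-j)-\chi(c_{n-1}/r-j)$. Then $|\alpha_n|\lesssim h/r$ and $\sum|\alpha_n|\lesssim1$. Moreover, $\alpha_n\neq0$ only for contacts with $|nh|\geq K_1/2$. We have to estimate
$$\K_{n,R'}=H_n(D)\C_{R'}(u,u,u)-\C_{R'}(u,u,H_n(D)u),\qquad h<R'\leq Z.$$

Let $I\ni nh$ have length $R'$; it occurs in $\X(t)$. The symbol of $\K_{n,R'}$ contains $H_n(\xi_4)-H_n(\xi_3)$, so all four frequencies are within $6R'$ of $\lambda_I$. We may therefore replace $u$ by $u_I$, and then $H_n$ by the tame symbol $H_n\varphi_{64R'}(\cdot-\lambda_I)$. Split $w=w_1+w_2$ with $w_1=\varphi(16D/R')w$. By \eqref{eq:four} and \eqref{eq:small},
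$$|\langle\K_{n,R'},w_1v_j\rangle|=|\langle\K_{n,R'},w_1A_ju_I\rangle|\lessapprox\delta r\,\bar\beta_I.$$
The function $w_2$ is the convolution of $w_x$ with a kernel which is $O((1+R'|x|)^{-2})$, hence $O(\psi/R')$. So
$$\|w_2v_j\|_2\lessapprox\frac{\delta^{1/2}r}{R'}\,g_{jj'}^{1/2},\qquad g_{jj'}:=\int\|v_j\overline{v_{j'}^{y+y'}}\|_2^2\,d\sigma(y').$$
Since $I$ is $18\delta$-good, $\|u_I\|_\infty\lesssim\delta^{1/2}R'$. By \eqref{eq:four}, $\|\K_{n,R'}\|_2\lessapprox\delta^{1/2}R'\bar\beta_I^{1/2}$. Altogether,
$$|\langle\K_{n,R'},wv_j\rangle|\lessapprox\delta r(\bar\beta_I+g_{jj'}).$$
Each $n$ occurs for $O(1)$ pairs, and each $I$ contains $|I|/h$ points $nh$. Thus
\begin{equation}\label{eq:comm}
\sum_{\mathcal P}\zeta_j|\langle[A_j,W]u,wv_j\rangle|\lessapprox\delta\X+\delta\sum_{\mathcal P}r\zeta_jg_{jj'}+h.
\end{equation}

\medskip
\textbf{Step 4: The motion of the windows.}
By Lemma \ref{L:blocks}(d),
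$$\dot A_j=\sum_{B=[a,b)}r^{-1}\chi'(c_B/r-j)\,\dot c_B\,(H_a-H_b).$$
Fix a block in this sum. The symbol $H_a-H_b$ is supported in $\Omega=\{|\xi-ah|\leq2|B|\}$, and Lemma \ref{L:blocks}(b) gives $\|\widehat u\|_{L^2(\Omega)}\lesssim(\delta|B|)^{1/2}$. Split $v_j$ sharply into its part in $|\xi-ah|\leq4|B|$ and its parts in $O(L)$ shells $d<|\xi-ah|\leq2d$, with $4|B|\leq d\lesssim r$.

The first part has $L^2$ norm $O((\delta|B|)^{1/2})$. The Fourier transform of the part in a shell has $L^1$ norm $O(\delta^{1/2}d)$. Since $|\widehat w(k)|\lesssim\|w_x\|_1/|k|$ for $k\neq0$, a shell contributes $O(\delta^{1/2}\|w_x\|_1)$ to $\widehat{wv_j}$ at each point of $\Omega$. By \eqref{eq:small}, $\|\widehat{wv_j}\|_{L^2(\Omega)}\lessapprox\delta r(\delta|B|)^{1/2}$. Hence $B$ contributes $\lessapprox\delta^2|B||\dot c_B|$ to $\langle\dot A_ju,wv_j\rangle$.

For the switch, we have $\mathcal J\lesssim\delta^2r^2$ and $|\dot\zeta_j|\lesssim r^{-2}\sum|B||\dot c_B|$, the sum being over the blocks with $\tilde\chi'(c_B/r-j)\neq0$. In both estimates, each block occurs for $O(1)$ pairs and has $|c_B|\geq K_1$. By Lemma \ref{L:motion},
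\begin{equation}\label{eq:moving}
\sum_{\mathcal P}\big(\zeta_j|\langle\dot A_ju,wv_j\rangle|+|\dot\zeta_j|\mathcal J\big)\lessapprox\delta(\X+h).
\end{equation}

We now combine \eqref{eq:Glimm}, \eqref{eq:boundary}, \eqref{eq:comm} and \eqref{eq:moving}, and take the supremum in $y$. By \eqref{eq:intX},
$$Y\lessapprox m(K_1/2)+\delta X(18\delta,K_1/2)+\delta Y+Th.$$
Since $\delta\lesssim N^{-1/4}$, the term $\delta Y$ is absorbed. Together with Step 1, this proves \eqref{eq:iter}. \qed

\section{Appendix A: The sources of localized mass and momentum.}

\begin{proof}[Proof of Lemma \ref{L:sources}]
Let $f$ be a high factor with frequencies $O(N)$, so that $f_x/N$ is also a high factor. We have
\begin{equation}\label{eq:ux}
|u_x^yf|\leq|\partial_x(u^y\bar f)|+|u^yf_x|.
\end{equation}
Together with \eqref{eq:factors}, this shows that each of the three weights satisfies
\begin{equation}\label{eq:weights}
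\|w\|_{L^\infty_{t,x}}\lesssim1,\qquad\|w_xf\|_{L^2_{t,x}}\lesssim\Y^{1/2}.
\end{equation}
The sources are real-linear in $F$. We split $Wu=\C_{\leq N/64}+\sum_{R\geq N/32}\C_R$, all arguments being $u$.

\medskip
\textbf{Case 1: Separated frequencies.}
Let $R\geq N/32$. By \eqref{eq:CR}, the contribution of $\C_R$ to $N^{-j}\iint wS^j$ is an average of terms
$$\iint w\,\bar f\,u^{y_1}\,Q_R(u^{y_2}\overline{u^{y_3}})$$
and their conjugates, with $f=v$ or $f=v_x/N$. The operator $Q_R$ annihilates the product of two copies of $u_{lo}$. Hence $\|Q_R(u^{y_2}\overline{u^{y_3}})\|_{L^2_{t,x}}\lesssim R^{-1}\Y^{1/2}$. By \eqref{eq:factors} and \eqref{eq:weights}, $\|\partial_x(w\bar fu^{y_1})\|_{L^2_{t,x}}\lesssim\Y^{1/2}$. So each term is $O(R^{-2}\Y)$, and the sum over $R$ is $O(N^{-2}\Y)$.

\medskip
\textbf{Case 2: Nearby frequencies.}
The densities $\rho_v$ and $p_v$ have the symbols $g_j(\xi_3,\xi_4)=\xi_{34}^ja(\xi_3)a(\xi_4)$, $j=0,1$. With $\varphi_*=\varphi_{N/64}$, the contribution of $\C_{\leq N/64}$ to $S^j$ is $\Lambda[\widehat V(k)q_j]$, where
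$$q_j=-i\varphi_*(k)\big[g_j(\xi_3+k,\xi_4)\varphi_*(\xi_3-\xi_2)-g_j(\xi_3,\xi_4-k)\varphi_*(\xi_4-\xi_1)\big].$$
This symbol is supported where all $|\xi_i|\in[N/4,4N]$, and it vanishes on $\{k=k'=0\}$. On the diagonal $\xi_1=\dots=\xi_4=\xi$, its differential is $-i(\xi^ja^2)'\,dk$, while $\omega_j=(\xi^ja^2)'$. So $q_j+ik\omega_j$ vanishes on $\{k=k'=0\}$, and vanishes to second order on $\{k=k'=l=0\}$. It is $N^j$ times a fixed smooth function of $(\xi_1,\dots,\xi_4)/N$.

We apply Taylor's formula in $(k,k')$, then in $(k,k',l)$, and multiply by a cutoff equal to $1$ on the support. Using $k^2=k\kappa-kk'$ and $k'^2=k'\kappa-kk'$, we get
$$\widehat V(k)q_j=-ik\widehat V(k)\omega_j+N^{j-2}\sum_n n\,\Gamma_n,\qquad n\in\{kk',\,k\kappa,\,k'\kappa,\,kl,\,k'l\},$$
with admissible $\Gamma_n$. By \eqref{eq:flux}, the first term gives $\iint w_x\Pi[\omega_j]$. It remains to prove that, for admissible $\Gamma$,
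\begin{equation}\label{eq:five}
\Big|\iint w\Lambda[n\Gamma]\Big|\lesssim\E+\Y.
\end{equation}

\textbf{Subcase 1: $n=kk'$, $k\kappa$ or $k'\kappa$.}
The symbols $k$ and $k'$ are derivatives on $f_1\bar f_2$ and $f_3\bar f_4$. So \eqref{eq:factors} gives the claim for $kk'$. The symbol $\kappa$ is a derivative on the whole product. We move it onto $w$ and use \eqref{eq:weights}.

\medskip
\textbf{Subcase 2: $n=kl$ or $k'l$.}
We have
$$\xi_1^2-\xi_2^2+\xi_3^2-\xi_4^2=2kl+2\kappa\xi_{34}=-2k'l+2\kappa\xi_{12}.$$
The two choices of $n$ are therefore symmetric, and we take $n=kl$. The equation gives
$$\Lambda[2ikl\,\Gamma]=-\partial_t\Lambda[\Gamma]-2\partial_x\Lambda[\xi_{34}\Gamma]+\mathcal Q.$$
In $\mathcal Q$, one of the $f_i$ is replaced by a translate of $\tilde a(D)(Wu)$. Thus $\mathcal Q$ is an average of products of six factors, three of them high, and $\|\mathcal Q\|_{L^1_{t,x}}\lesssim\Y$. We integrate by parts against $w$. The terms at the endpoints of the time interval are $O(\E)$, and we are left with
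\begin{equation}\label{eq:left}
\iint\big(w_t\Lambda[\Gamma]+2w_x\Lambda[\xi_{34}\Gamma]\big).
\end{equation}
This vanishes for $w=1$, and it is bounded by \eqref{eq:null} for $w=M$.

For $w=P/N$, we have $w_t=-N^{-1}(e^y+\Pi(\rho^y))$. The term containing $\Pi(\rho^y)$ has eight factors, four of them high, and at most one derivative. It is $O(\Y)$ by \eqref{eq:factors} and \eqref{eq:ux}. In the notation of the proof of \eqref{eq:null}, $e^y$ has symbol $2\eta^2$. So the rest of \eqref{eq:left} has symbol
$$2N^{-1}\eta(\xi_{34}-\eta)\Gamma=N^{-1}\eta\big[(\xi_3-\eta_2)+(\xi_4-\eta_1)\big]\Gamma.$$
After integration in $x$, we have $\eta_1-\eta_2=-\kappa$. Therefore
$$\eta=(\eta_1-\xi_4)+(\xi_4+\kappa/2)=(\eta_2-\xi_3)+(\xi_3-\kappa/2).$$
We use the first expression with $\xi_3-\eta_2$, and the second with $\xi_4-\eta_1$. One type of term has the symbol $N^{-1}(\xi_3-\eta_2)(\xi_4-\eta_1)\Gamma$, which puts one derivative on each of $f_3\overline{u^y}$ and $\bar f_4u^y$. The other has one such difference times an admissible symbol, as in the proof of \eqref{eq:null}. Both are $O(\Y)$ by \eqref{eq:factors}. This proves \eqref{eq:five}.
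\end{proof}

\section{Appendix B: Properties of the convex minorant.}

\begin{proof}[Proof of Lemma \ref{L:blocks}]
The sequence $f_n$ is non-increasing, with values in $[0,1]$. So $\Sigma_n$ grows quadratically as $n\to\pm\infty$, and so does $\Sigma_n^*$. Since $\Sigma^*$ is affine between consecutive contacts, the contacts are unbounded in both directions. If $n$ is a contact and $p\geq1$, then $\Sigma^*\leq\Sigma$ and convexity give
\begin{equation}\label{eq:contact}
\frac1p\sum_{i=n-p}^{n-1}z_i\leq c_{n-1}\leq c_n\leq\frac1p\sum_{i=n}^{n+p-1}z_i.
\end{equation}

(a) With $p=1$, we get $c_n-c_{n-1}\leq z_n-z_{n-1}\leq h$ at a contact. At other indices, $c_n=c_{n-1}$. On a block $[a,b)$, the same inequality gives $z_{b-1}\leq c_B\leq z_a$, which implies the remaining claims.

(b) By \eqref{eq:contact},
$$\frac1p\sum_{i=0}^{p-1}(f_{n-1-i}-f_{n+i})\leq\delta ph.$$
The summands are non-negative and non-decreasing in $i$. Taking $p=2i$, we get $f_{n-1-i}-f_{n+i}\leq4i\delta h$ for $i\geq1$. For $i=\lceil d/h\rceil+1\leq3d/h$, the left side is at least $\mu_t([nh-d,nh+d])$.

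(c) Let $\gamma=\mu_t((\lambda_I,\infty))/\delta$. Since $I$ is $2^{-16}\delta$-good, $z_i$ lies between the two increasing sequences
$$z_i^\pm=ih+\gamma\pm2^{-16}(|ih-\lambda_I|+|I|).$$
Let $n$ be in the block $[a,b)$. By \eqref{eq:contact}, $c_n$ is at most the mean of the $z_i$ over $a\leq i\leq n$, and at least their mean over $n\leq i<b$. Hence $z_n^-\leq c_n\leq z_n^+$.

(d) By (a), $\Sigma_n^*$ is the minimum of finitely many convex combinations of the $C^1$ functions $\Sigma_i(t)$. So it is Lipschitz. Fix a time at which all the $\Sigma_n^*$ are differentiable. A non-negative function has zero derivative at an interior point where it vanishes and is differentiable. We apply this to $\Sigma_n-\Sigma_n^*$ at the contacts, and to $c_n-c_{n-1}$ at the other indices. It follows that $\dot c_n$ is constant on each block $[a,b)$, and that $(b-a)\dot c_B=\dot\Sigma_b-\dot\Sigma_a=\delta^{-1}\sum_{n\in B}\dot f_n$.
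\end{proof}

\end{document}
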